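# The exact topological complexity of solving a polynomial equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smale asked how many branchings an algorithm needs to approximate all roots of a complex polynomial of degree $n$. We prove that the answer is exactly $n-\min_p D_p(n)$, where $D_p(n)$ is the sum of the digits of $n$ in the prime base $p$. We also determine, for all $d,n\ge2$, the Schwarz genus and the Lusternik–Schnirelmann category associated with configurations of $n$ points in $\mathbb R^d$. This disproves conjectures of Arone and Roth. Finally, we determine the complexity of finding one root up to a logarithmic factor. It is $O(\log^2 n)$ for infinitely many $n$.

## 1. Introduction

Throughout, $n\ge2$. Put
$$D=D(n)=\min_{p\text{ prime}}D_p(n),$$
and let $q(n)$ be the largest prime power dividing $n$. Thus $D=1$ exactly when $n$ is a prime power.

Let $\mathcal P=\mathcal P_n\cong\mathbb C^n$ be the space of monic polynomials of degree $n$ in $t$. Fix a compact neighbourhood $\mathcal C$ of $t^n$, for example the polynomials with all coefficients of modulus at most $1$. For $m\in\{1,n\}$ put
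$$R(f)=\{z\in\mathbb C^m:(t-z_1)\cdots(t-z_m)\text{ divides }f\}.$$
We use the maximum norm on $\mathbb C^m$.

Following Smale [Sm], an *algorithm* is a finite rooted tree whose input is the real and imaginary parts of the coefficients of $f$. Computation nodes perform real rational operations. Branching nodes test an inequality and have two successors. The algorithm has *accuracy* $\varepsilon$ if its output is at distance less than $\varepsilon$ from $R(f)$ for every $f\in\mathcal C$.

Let $\tau_m(n,\varepsilon)$ be the least number of branching nodes in such an algorithm. Write $\tau_{\rm all}(n)$ and $\tau_{\rm one}(n)$ for its supremum over $\varepsilon>0$ when $m=n$ and $m=1$ respectively. This is also its value for all sufficiently small $\varepsilon$.

Let $F(d,n)$ be the space of $n$ distinct ordered points in $\mathbb R^d$, and let $B(d,n)=F(d,n)/\Sigma_n$. The *Schwarz genus* of a covering is the least number of open sets that cover the base and admit sections. Let $g(d,n)$ be the genus of $F(d,n)\to B(d,n)$. Category is normalized by $\operatorname{cat}(\text{point})=0$.

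### Previous results

Smale [Sm] proved $\tau_{\rm all}(n)\ge g(2,n)-1$ and deduced a lower bound of order $(\log n)^{2/3}$. Vassiliev [V1, V2] proved
$$n-D\ \le\ g(2,n)-1\ \le\ \tau_{\rm all}(n)\ \le\ n-1,$$
which settles the prime power case. He also proved $\tau_{\rm one}(n)=n-1$ for prime powers. This gives $q(n)-1\le\tau_{\rm one}(n)\le n-1$ in general.

De Concini, Procesi and Salvetti [DPS] proved $g(2,6)=5$. Arone [A] proved $g(2,n)<n$ when $n$ is neither a prime power nor twice a prime power, and also when $n=2p$ with $p$ an odd prime. He conjectured that $g(2,n)=n$ whenever $H_{n-1}(\Sigma_n;H^{n-1}(F(2,n)))\neq0$, and showed that this group is nonzero for $n=18$. He also asked for the exact genus, which is still listed as unknown in [CG]. These upper bounds for the genus concern only polynomials without multiple roots, so they do not give upper bounds for $\tau_{\rm all}$.

For general $d$, Roth [R] (using the prime $2$) and Karasev [K] (using all primes) proved
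$$g(d,n)\ge(d-1)(n-D)+1.\tag{1}$$
Roth conjectured that $\operatorname{cat}B(d,n)=(d-1)(n-1)$. This is known for $d=2$ and for prime powers $n$ [R, K, BLZ].

### New results

**Theorem A.** For every $n\ge2$,
$$\tau_{\rm all}(n)=n-D(n).$$

For example, degrees $6$, $15$ and $18$ need exactly $4$, $12$ and $16$ branchings.

**Theorem B.** For all $d,n\ge2$,
$$g(d,n)=(d-1)(n-D(n))+1.$$

This answers Arone's question. Since $g(2,18)=17$, it disproves his conjecture.

**Theorem C.** For all $d,n\ge2$,
$$\operatorname{cat}B(d,n)=(d-1)(n-D(n))+D(n)-1.$$

So Roth's conjecture holds only when $d=2$ or $n$ is a prime power.

**Theorem D.** With $q=q(n)$,
$$q-1\le\tau_{\rm one}(n)<q\log_2(4n/q).$$
If $n$ is not a prime power, then also $\tau_{\rm one}(n)\le\lceil n/2\rceil$.

For $n=\operatorname{lcm}(1,\dots,x)$ we have $q\le x=O(\log n)$. In these degrees one root costs $O(\log^2n)$ branchings, while all roots cost $n-O(\log n)$.

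The new assertions are the upper bounds in Theorems A, B and D, and both bounds in Theorem C. We do not determine $\tau_{\rm one}$ exactly, and we make no claim about the number of arithmetic operations in our algorithms.

### Method

Once a polynomial is split into $r$ factors, $n-r$ branchings suffice to find its roots. For each prime $p$ there is a type of splitting with $r=D_p(n)$ for which the number of possible splittings is prime to $p$. We combine these conditional solutions by a transfer in stable homotopy.

For sphere bundles, transfer arguments of this kind are standard in the metastable range; see [C]. Theorem B adapts them to joins. Theorem A must also handle multiple roots, which cause two difficulties.

First, the coverings are branched, so the usual stable transfer is unavailable. Section 4 constructs a transfer from the fact that multiplication of polynomials is a proper map between vector spaces of equal dimension.

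Second, $\mathcal P$ has dimension $2n$, which is outside the stable range. Section 5 uses sorting operators to show that all obstruction groups nevertheless vanish above degree $n-1$.

### Facts used

Besides (1) and textbook algebraic topology, we use the following.

* **(F1)** A finite covering of a paracompact space has genus at most $k$ if and only if its $k$-fold fibrewise join has a section. If the base has the homotopy type of an $e$-dimensional complex, the genus is at most $e+1$ [Sc].
* **(F2)** $B(d,n)$ deformation retracts onto a finite complex of dimension $(d-1)(n-1)$ [BZ]. The space $F(d,n)$ is $(d-2)$-connected, and its mod $p$ cohomology has $n-1$ classes of degree $d-1$ with nonzero product (Fadell–Neuwirth and F. Cohen; see [R, §3]).
* **(F3)** Let $q$ be a power of $p$ and $W_q=\mathbb R^q/\text{diagonal}$. The bundle over $B(d,q)$ associated with $W_q^{\oplus(d-1)}$ has nonzero Euler class with orientation-twisted $\mathbb F_p$ coefficients [V1, K, BZ].
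* **(F4)** Given finitely many semialgebraic subsets of $\mathbb R^N$, there is a locally finite triangulation of $\mathbb R^N$ in which each is a union of open simplices [Ł].

We also need two arithmetic facts. The base-$p$ expansion writes $n=n_1+\dots+n_r$ as a sum of $r=D_p(n)$ powers of $p$. Legendre's formula $v_p(n!)=(n-D_p(n))/(p-1)$ gives
$$p\nmid\frac{n!}{n_1!\cdots n_r!}.\tag{2}$$
Also
$$2D\le n.\tag{3}$$
For $n\le5$ this holds because $D=1$. For $n\ge6$ use $D\le D_2(n)\le\log_2(n+1)\le n/2$.

## 2. Sections of diagrams

We work with compactly generated spaces. Let $K$ be a connected, locally finite, finite-dimensional simplicial complex. The simplices of its barycentric subdivision $K'$ are chains $\sigma_0<\dots<\sigma_j$.

The *dual cone* $\sigma^*$ is the union of the simplices of $K'$ with $\sigma_0\ge\sigma$. It is compact and contractible, and it lies in the open star of $\sigma$. If $\tau\le\sigma$, then $\sigma^*\subset\tau^*$.

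A *diagram* $Y$ assigns an object $Y(\sigma)$ to each simplex, with functorial maps $Y(\sigma)\to Y(\tau)$ for $\tau\le\sigma$. A *section* of a diagram of spaces is a compatible family of maps
$$s_\sigma:\sigma^*\to Y(\sigma).$$
Equivalently, it maps each simplex $\sigma_0<\dots<\sigma_j$ of $K'$ to $Y(\sigma_0)$, compatibly with faces. Functors, such as the $k$-fold join $Y^{*k}$, are applied to diagrams objectwise.

For a diagram $M$ of abelian groups, $H^*(K;M)$ is the cohomology of
$$C^j(K;M)=\prod_{\sigma_0<\dots<\sigma_j}M(\sigma_0).$$
The coboundary is the usual alternating sum, with $M(\sigma_1)\to M(\sigma_0)$ applied to the zeroth term. Short exact sequences of diagrams give long exact cohomology sequences.

**Lemma 2.1.** Let $Y\to Z$ be a map of diagrams of simply connected spaces. Suppose $Z$ has a section and $H^j(K;\pi_j(Z,Y))=0$ for all $j\ge2$. Then $Y$ has a section.

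*Proof.* This is the usual obstruction argument. Replace $Z$ by the objectwise mapping cylinder. By simple connectivity, the relative homotopy groups are abelian and independent of base points, so they form diagrams. We can also deform the section into $Y$ on the $1$-skeleton of $K'$.

Suppose the section takes the $(j-1)$-skeleton into $Y$. Its restrictions to $j$-simplices define an element of $C^j(K;\pi_j(Z,Y))$. This is a cocycle by the homotopy addition theorem. Deformations on the $(j-1)$-simplices, relative to their boundaries, change it by an arbitrary coboundary. We may therefore make it zero and deform the $j$-skeleton into $Y$.

Each deformation extends to higher simplices by the homotopy extension property, applied on $\sigma_0<\dots<\sigma_i$ with target $Z(\sigma_0)$. The process stops at $\dim K$. ∎

A *stable section* of $Y$ is a section of $\Omega^N(S^N\wedge Y_+)$ for some $N\ge1$. Collapsing $Y$ to a point gives its *augmentation* $|K|\to\Omega^NS^N$. The component containing the image is the *degree* of the stable section. By suspension, loop sum and loop inverse, the possible degrees form a subgroup of $\mathbb Z$.

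Call $Y$ *stably solvable* if this subgroup is $\mathbb Z$. It suffices to find, for each prime $p$, a stable section of degree prime to $p$.

Write $Q=\Omega^\infty\Sigma^\infty$. For an unbased space $X$, let $Q_1X$ be the homotopy fibre of $Q(X_+)\to QS^0$ over the identity. There is a natural map $X\to Q_1X$. A choice of base point gives a weak equivalence $Q(X_+)\to QX\times QS^0$, which identifies this map with $X\to QX$.

Suppose $X$ is a $(k-2)$-connected CW complex, with $k\ge3$. Then $Q_1X$ is simply connected, and the Freudenthal suspension theorem gives
$$\pi_j(Q_1X,X)=0\qquad(j\le2k-3).\tag{4}$$

**Proposition 2.2.** Let $Y$ be a stably solvable diagram of $(k-2)$-connected CW complexes, with $k\ge3$.

(a) If $H^j(K;\pi_j(Q_1Y,Y))=0$ for all $j\ge2k-2$, then $Y$ has a section.

(b) If $(2k-2)(2^c-1)>\dim K$, then $Y^{*c}$ has a section.

*Proof.* We first show that $Q_1Y$ has a section. Take a stable section of degree one, with augmentation $a$. The degree-one component of $\Omega^NS^N$ is a connected monoid of CW type under composition, so it has a homotopy inverse. Hence there is $b:|K|\to\Omega^NS^N$ such that $x\mapsto a(x)\circ b(x)$ is homotopic to the constant map at the identity. Precompose the stable section with $b$. Together with this homotopy, it is a section of $Q_1Y$.

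Part (a) now follows from (4) and Lemma 2.1.

For (b), put $a_c=(2k-2)(2^c-1)$. We construct diagrams $A_c$ of $(a_c-2)$-connected CW complexes with maps $A_c\to Y^{*c}$, starting from $A_0=\varnothing$.

Given $A_c$, put $X=A_c*Y$. Its values are $(a_c+k-2)$-connected. It receives a map from $Y$, so $Q_1X$ has a section. Let $A_{c+1}(\sigma)$ be the realization of the singular complex of the homotopy pullback of
$$\sigma^*\longrightarrow Q_1X(\sigma)\longleftarrow X(\sigma).$$
This defines a diagram mapping to $X$, and hence to $Y^{*(c+1)}$. Since $\sigma^*$ is contractible, (4) shows that its values have connectivity at least
$$2(a_c+k)-4=a_{c+1}-2.$$

If $a_c>\dim K$, a section of $A_c$ can be built simplex by simplex. Its image is a section of $Y^{*c}$. ∎

## 3. The root diagram

Fix $m\in\{1,n\}$. List the roots $z_1,\dots,z_n$ of $f$ lexicographically, first by real part and then by imaginary part. For $I\subset J\subset\{1,\dots,n-1\}$ define
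$$S_J=\{f:\operatorname{Re}z_i=\operatorname{Re}z_{i+1}\iff i\in J\},$$
$$S_{J,I}=\{f\in S_J:z_i=z_{i+1}\iff i\in I\}.$$
The listing is continuous on each $S_J$. The roots lie on $n-|J|$ vertical lines. Recording the lowest root on each line, and the gaps $u_i=\operatorname{Im}(z_{i+1}-z_i)$ for $i\in J$, gives a homeomorphism
$$S_J\cong\mathbb R^{2(n-|J|)}\times[0,\infty)^J.\tag{5}$$

By (F4), choose a triangulation $K$ of $\mathcal P$ in which every $S_{J,I}$ is a union of open simplices. Call such a triangulation *adapted*.

A *sheet* over a closed simplex $\sigma$ is a continuous map $\zeta:\sigma\to\mathbb C^m$ with $\zeta(f)\in R(f)$. Let $R(\sigma)$ be the set of sheets. Restriction makes $R$ a diagram of sets.

**Lemma 3.1.** For $f$ in the interior of $\sigma$, evaluation $R(\sigma)\to R(f)$ is bijective. The restriction maps of $R$ are surjective.

*Proof.* On the open simplex, the lexicographic roots are continuous and have a constant pattern of coincidences. So each point of $R(f)$ lies on a unique continuous selection over the open simplex.

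At a boundary point $f_0$, the set of limiting values of this selection is nonempty and connected. Indeed, the selection is bounded, and small convex neighbourhoods of $f_0$ meet the open simplex in connected sets. The limiting values lie in the finite set $R(f_0)$, so there is exactly one. Thus the selection extends continuously to $\sigma$.

By continuity of roots, every point of $R(f_0)$ is such a limit. This gives surjectivity. ∎

The next lemma is the approximation step used by Vassiliev.

**Lemma 3.2.** Suppose $\mathcal C$ is covered by relatively open sets $U_1,\dots,U_k$ carrying continuous maps $w_i:U_i\to\mathbb C^m$ with $\operatorname{dist}(w_i(f),R(f))<\varepsilon$. Then $\tau_m(n,\varepsilon)\le k-1$.

*Proof.* Take a subordinate partition of unity $\varphi_i$. Choose real polynomials $P_i$ with $|P_i-\varphi_i|<1/(3k)$ on $\mathcal C$. On the compact set $C_i=\{\varphi_i\ge1/(3k)\}$, approximate $w_i$ by a real polynomial map that still has error less than $\varepsilon$.

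Test $P_i>2/(3k)$ for $i=1,\dots,k-1$ in turn. At the first success we have $f\in C_i$, and we output the $i$th polynomial map. If all tests fail, then $\varphi_i(f)<1/k$ for all $i<k$. Hence $f\in C_k$, and we output the last map. ∎

**Proposition 3.3.** If $R^{*k}$ has a section for every adapted triangulation, then $\tau_m(n,\varepsilon)\le k-1$ for every $\varepsilon>0$.

*Proof.* Subdivide until every sheet over a simplex meeting $\mathcal C$ has image of diameter at most $\varepsilon/3$. This is possible by uniform continuity of finitely many sheets.

The join coordinates of a section are continuous functions $\varphi_1,\dots,\varphi_k$ on $\mathcal P$ with sum $1$. Put $U_i=\mathcal C\cap\{\varphi_i>0\}$, and fix $i$. For each vertex $v$, the $i$th join label is a locally constant map
$$\ell_v:U_i\cap v^*\to R(v)\subset\mathbb C^m.$$

Suppose $f\in U_i$ lies in the open simplex $\sigma_0<\dots<\sigma_j$ of $K'$. Then $f\in v^*$ exactly when $v\in\sigma_0$. The corresponding labels $\ell_v(f)$ are values of a single sheet over $\sigma_0$. By Lemma 3.1 this sheet extends to $\sigma_j$, which contains $f$. So the labels are within $\varepsilon/3$ of each other and of $R(f)$.

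Choose one of these labels and call it $y(f)$. The sets $v^*$ form a locally finite closed cover. Hence each $f\in U_i$ has a neighbourhood on which $|y(f')-y(f)|\le\varepsilon/3$. Patch the constants $y(f)$ by a partition of unity subordinate to these neighbourhoods. This gives a continuous $w_i$ with $|w_i-y|\le\varepsilon/3$. Lemma 3.2 now applies. ∎

## 4. A transfer for multiplication of polynomials

Let $n=n_1+\dots+n_r$, with all $n_i\ge1$. Consider
$$\mu:\mathcal Q=\mathcal P_{n_1}\times\dots\times\mathcal P_{n_r}\longrightarrow\mathcal P,\qquad\mu(g_1,\dots,g_r)=g_1\cdots g_r.$$
This is a holomorphic map $\mathbb C^n\to\mathbb C^n$. It is proper, because bounded coefficients are equivalent to bounded roots. Counting the preimages of a generic polynomial gives
$$\deg\mu=\frac{n!}{n_1!\cdots n_r!}.$$
In this section assume
$$k\ge n-r+1\quad\text{if }m=n,\qquad k\ge n_1\quad\text{if }m=1.\tag{6}$$

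We begin with a variant of Vassiliev's algorithm.

**Lemma 4.1.** For every continuous $\delta:\mathcal Q\to(0,\infty)$, there are an open cover $U_1,\dots,U_k$ of $\mathcal Q$ and continuous maps $w_j:U_j\to\mathbb C^m$ with
$$\operatorname{dist}(w_j(g),R(\mu(g)))<\delta(g).$$

*Proof.* Suppose $m=n$. For each factor, sort the real parts of its roots. There are $n-r$ consecutive gaps in total, each a continuous function of $g$. Let $U_j$ be the open set where no gap equals $j\delta(g)/(kn)$. There are more thresholds than gaps, so these sets cover $\mathcal Q$.

On $U_j$, divide the roots of each factor into clusters by cutting at the gaps larger than the threshold. The cluster sizes are locally constant, and each cluster varies continuously as a multiset.

Within each cluster, sort the real parts $x_1\le x_2\le\cdots$ and, separately, the imaginary parts $y_1\le y_2\le\cdots$. Output the numbers $x_a+\sqrt{-1}\,y_a$. They depend continuously on $g$. Match the $a$th output to the root with the $a$th imaginary part. The error is at most the width of the cluster, which is at most $(n-1)\delta(g)/n$.

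If $m=1$, apply this construction to $g_1$ alone and keep its first output. ∎

Taking $r=1$ and using Lemma 3.2 recovers the bound $\tau_m(n,\varepsilon)\le n-1$.

**Proposition 4.2.** Under (6), for every adapted triangulation, $R^{*k}$ has a stable section of degree $n!/(n_1!\cdots n_r!)$.

*Proof.* **Step 1: rounding approximate roots to sheets.** Let $f$ lie in the open star of $\sigma$, so that it is interior to some $\rho\ge\sigma$. For $z\in R(f)$, let $\lambda_\sigma(f,z)\in R(\sigma)$ be the restriction of the sheet over $\rho$ through $z$.

The function $\lambda_\sigma$ is locally constant. Indeed, its domain is the union of finitely many relatively closed graphs of sheets, and it is constant on each graph.

Since $\sigma^*$ is compact, there is $\eta_\sigma>0$ such that
$$f\in\sigma^*,\quad z,z'\in R(f),\quad|z-z'|<2\eta_\sigma\quad\Longrightarrow\quad\lambda_\sigma(f,z)=\lambda_\sigma(f,z').$$
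By local finiteness, choose a continuous $\eta:\mathcal P\to(0,\infty)$ with $\eta\le\eta_\sigma$ on each $\sigma^*$.

If $f\in\sigma^*$ and $\operatorname{dist}(w,R(f))<\eta(f)$, put $\lambda_\sigma(f,w)=\lambda_\sigma(f,z)$ for any $z\in R(f)$ with $|z-w|<\eta(f)$. This is well defined. It is locally constant by continuity of roots, and it commutes with restriction to faces of $\sigma$.

**Step 2: using factorizations of nearby polynomials.** Choose a continuous $\beta:\mathcal P\to(0,\infty)$ such that $|f'-f|<\beta(f)$ implies
$$\eta(f')<2\eta(f),\qquad d_H(R(f'),R(f))<\eta(f)/2.$$
Here $d_H$ is Hausdorff distance. A constant $\beta$ works on each compact set, and these constants can be patched by a partition of unity.

Apply Lemma 4.1 with $\delta=(\eta\circ\mu)/4$, and take a partition of unity $\varphi_j$ subordinate to the resulting cover. If $g\in U_j$ and $|\mu(g)-f|<\beta(f)$, then $\operatorname{dist}(w_j(g),R(f))<\eta(f)$. Therefore
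$$y_\sigma(f,g)=\sum_{j=1}^k\varphi_j(g)\,\lambda_\sigma(f,w_j(g))\ \in R(\sigma)^{*k}$$
is defined and continuous for $f\in\sigma^*$ and $|\mu(g)-f|<\beta(f)$. The sum is in join coordinates, with zero terms omitted.

**Step 3: collapse.** Let $\theta:\mathbb C^n\to S^{2n}$ be the degree-one map collapsing the complement of the open unit ball. Identify $\mathcal Q\cup\{\infty\}$ with $S^{2n}$. For $f\in\sigma^*$ define
$$s_\sigma(f)(g)=
\begin{cases}
\theta\!\left(\dfrac{\mu(g)-f}{\beta(f)}\right)\wedge y_\sigma(f,g),&|\mu(g)-f|<\beta(f),\\[2mm]
*,&\text{otherwise.}
\end{cases}$$
This is jointly continuous in $f$ and $g$. At the boundary of the first region, the sphere coordinate tends to the base point and $R(\sigma)^{*k}$ is compact. Near $g=\infty$ the map is constant, because $\mu$ is proper and $\sigma^*$ is compact.

The maps $s_\sigma$ are compatible, so they form a stable section. Its augmentation at $f$ is $g\mapsto\theta((\mu(g)-f)/\beta(f))$, which has degree $\deg\mu$. ∎

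## 5. Vanishing of the unstable obstructions

**Theorem 5.1.** Let $K$ be adapted, and let $M$ be any functor from nonempty finite sets to abelian groups. Then
$$H^j(K;M\circ R)=0\qquad(j\ge n).$$

*Proof.* **Step 1: constant coefficients on a locally closed set.** Let $S$ be a locally closed union of open simplices. For a diagram $N$, let $N_S$ agree with $N$ on the simplices of $S$ and be zero elsewhere. If $S'\subset S$ is a relatively closed union of open simplices, there is an exact sequence
$$0\to N_{S'}\to N_S\to N_{S\setminus S'}\to0.\tag{7}$$

Let $A$ be a constant diagram. If $U$ is an open union of open simplices, then $C^*(K;A_U)$ is the cochain complex of the full subcomplex of $K'$ on the barycentres in $U$. This subcomplex is a deformation retract of $U$. Taking $U=\mathcal P\setminus(\overline S\setminus S)$, we obtain from (7)
$$H^j(K;A_S)=H^j(U,U\setminus S;A).$$
Alexander duality in the oriented $2n$-manifold $U$ gives
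$$H_j(U,U\setminus S;\mathbb Z)\cong H_c^{2n-j}(S;\mathbb Z).$$
The universal coefficient theorem now yields the following.

$(*)$ *Suppose $S\cong\mathbb R^a\times[0,\infty)^b$. Then $H^*(K;A_S)$ vanishes if $b>0$, and is concentrated in degree $2n-a$ if $b=0$.*

The sets $\bigcup_{|J|\ge i}S_J$ are closed, and their successive differences are topological disjoint unions of the $S_J$. By (7), it suffices to prove the asserted vanishing for each $(M\circ R)_{S_J}$. Fix $J$.

**Step 2: sorting operators.** Let $\mathcal W$ be the set of words of length $n$ containing each of $1,\dots,m$ once and $0$ in all other positions. For $f\in S_J$, a word determines the point $(z_{a_1},\dots,z_{a_m})\in R(f)$, where $a_i$ is the position of the letter $i$.

A subset $I\subset\{1,\dots,n-1\}$ divides the positions into blocks, by joining $i$ to $i+1$ for $i\in I$. On $S_{J,I}$, two words determine the same point exactly when they differ by permutations within these blocks.

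Let $\pi_I:\mathcal W\to\mathcal W$ sort each block into weakly increasing order, and write $\pi_i=\pi_{\{i\}}$. These operators give the familiar action of the $0$-Hecke monoid. We need two properties:

* $\pi_{I'}\pi_I=\pi_{I'}$ whenever $I\subset I'$.
* By bubble sort, $\pi_I$ is a product of the $\pi_i$ with $i\in I$, each occurring at least once.

On $S_J$, the diagram $R$ is therefore identified with the diagram having value $\pi_I\mathcal W$ on $S_{J,I}$, and restriction map $\pi_{I'}$ to $S_{J,I'}$.

Put $V=M(\mathcal W)$. The sorting operators act on $V$. Since functors preserve retracts, $M\circ R$ has value $\pi_IV$ on $S_{J,I}$, again with restriction maps $\pi_{I'}$.

**Step 3: a filtration of $V$.** Let $\mathcal H$ be the finite monoid of self-maps of $\mathcal W$ generated by the $\pi_i$. For $h\in\mathcal H$, let $\nu(h)$ be the sum, over $w\in\mathcal W$, of the number of inversions of $h(w)$. Sorting an adjacent pair either does nothing or removes one inversion. Hence
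$$\pi_ih=h\quad\text{or}\quad\nu(\pi_ih)<\nu(h).$$

Enumerate $\mathcal H$ as $h_1,h_2,\dots$ with $\nu$ nondecreasing, and put
$$V_0=0,\qquad V_s=h_1V+\dots+h_sV.$$
These subgroups are $\mathcal H$-invariant. The last is $V$, since $\mathcal H$ contains the identity.

Let $T_s=\{i:\pi_ih_s=h_s\}$. On $A_s=V_s/V_{s-1}$, the operator $\pi_i$ is the identity if $i\in T_s$ and zero otherwise. Consequently $\pi_I$ is the identity on $A_s$ if $I\subset T_s$ and zero otherwise.

Taking the image of an idempotent is exact. So the subdiagrams with values $\pi_IV_s$ filter $(M\circ R)_{S_J}$, and the $s$th quotient is the constant diagram $A_s$ supported on
$$\{f\in S_J:u_i>0\text{ for all }i\in J\setminus T_s\}.$$
By (5), this set is homeomorphic to
$$\mathbb R^{\,2(n-|J|)+|J\setminus T_s|}\times[0,\infty)^{J\cap T_s}.$$

By $(*)$, the quotient has no cohomology unless $J\cap T_s=\varnothing$. In that case its cohomology is concentrated in degree $|J|\le n-1$. The long exact sequences of the filtration finish the proof. ∎

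## 6. Proofs of Theorems A and D

The $k$-fold join of a nonempty finite set is $(k-2)$-connected. For $k\ge3$ and $j\ge2$, the assignment
$$E\longmapsto\pi_j\big(Q_1(E^{*k}),E^{*k}\big)$$
is a functor from nonempty finite sets to abelian groups. Theorem 5.1 and Propositions 2.2(a) and 3.3 therefore give the following.

**Corollary 6.1.** Suppose $k\ge3$, $2k-2\ge n$, and $R^{*k}$ is stably solvable for every adapted triangulation. Then $\tau_m(n,\varepsilon)\le k-1$ for every $\varepsilon>0$.

For prime powers, the required upper bounds follow from $\tau_m\le n-1$. In the next two arguments we assume that $n$ is not a prime power, so $n\ge6$.

**Upper bound in Theorem A.** Take $m=n$ and $k=n-D+1$. For each prime $p$, decompose $n$ into $r=D_p(n)$ powers of $p$. Then $k\ge n-r+1$. By Proposition 4.2 and (2), $R^{*k}$ has a stable section of degree prime to $p$. Hence it is stably solvable.

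By (3), we have $2k-2=2(n-D)\ge n$, and so also $k\ge3$. Corollary 6.1 gives $\tau_{\rm all}(n)\le n-D$.

**Upper bounds in Theorem D.** Take $m=1$, and note that $3\le q\le n/2$. For each prime $p$ use the decomposition with $n_1=p^{v_p(n)}\le q$ and $n_2=n-n_1$. Lucas's theorem gives $p\nmid\binom n{n_1}$. By Proposition 4.2, $R^{*k}$ is stably solvable for every $k\ge q$.

Corollary 6.1 with $k=\lceil n/2\rceil+1$ gives $\tau_{\rm one}(n)\le\lceil n/2\rceil$.

Next let $c$ be the least integer with $2^c>1+n/(q-1)$. Then $(2q-2)(2^c-1)>2n=\dim K$. By Proposition 2.2(b), $R^{*qc}$ has a section, so $\tau_{\rm one}(n)\le qc-1$. The stated bound follows from
$$2^c\le2+\frac{2n}{q-1}\le\frac nq+\frac{3n}q=\frac{4n}q.$$

**Lower bounds.** These are due to Smale and Vassiliev. We recall the argument to confirm that it applies with our conventions.

Over the squarefree polynomials, identified with $B(2,n)$, the sets $R(f)$ form a covering. Take a compact deformation retract $L$ of $B(2,n)$, and scale the roots so that $L\subset\mathcal C$. Let $\varepsilon$ be less than half the minimum separation of roots on $L$.

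The output at a leaf of an algorithm is a rational map. It is defined, and has error less than $\varepsilon$, on an open neighbourhood in $L$ of the inputs reaching that leaf. Rounding to the nearest point of $R(f)$ gives a section there. Thus the number of leaves, which is one more than the number of branchings, is at least the genus of the covering.

For $m=n$, inequality (1) now gives $\tau_{\rm all}(n)\ge n-D$.

For $m=1$, applying an algorithm to $h^{n/q}$, with $h\in\mathcal P_q$, reduces the lower bound to degree $q$. Suppose $q-1$ open sets covering $B(2,q)$ each admit a choice of root. A partition of unity then assigns weights of sum $1$ to the $q$ roots, with at least one weight zero. This is a nowhere-zero section of the bundle with fibre $W_q$, contradicting (F3). Hence $\tau_{\rm one}(n)\ge q-1$. ∎

## 7. Configuration spaces

Put $e=(d-1)(n-D)$. By (F2), choose a finite simplicial complex $K\subset B(d,n)$ which is a deformation retract and has dimension $(d-1)(n-1)$.

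### Proof of Theorem B

By (1), only the upper bound is needed. For prime powers it follows from (F1), so assume $n\ge6$. Put $k=e+1\ge3$.

Let $E(\sigma)$ be the set of sections of $F(d,n)\to B(d,n)$ over $\sigma$. This set canonically trivializes the covering over the open star of $\sigma$. Hence sections of $E^{*k}$ are exactly sections of the fibrewise join over $K$.

Fix a prime $p$. Write $n=n_1+\dots+n_r$ as in (2), and put $H=\prod_i\Sigma_{n_i}$. The covering $F(d,n)\to F(d,n)/H$ is pulled back from
$$\prod_iF(d,n_i)\longrightarrow\prod_iB(d,n_i).$$
By (F1) and (F2), its genus is at most $(d-1)(n-r)+1\le k$.

Let $\pi:K_H\to K$ be the restriction of $F(d,n)/H\to B(d,n)$. The preceding bound shows that the pullback to $K_H$ of the fibrewise join has a section $y$.

Choose a continuous $\alpha:K_H\to\mathbb R^N$ sending distinct points of each fibre to points more than $2$ apart. A rescaled embedding does this. Let $\theta:\mathbb R^N\to S^N$ collapse the complement of the open unit ball. Over $x\in K$ define
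$$v\longmapsto\theta(v-\alpha(\tilde x))\wedge y(\tilde x)$$
if $|v-\alpha(\tilde x)|<1$ for some $\tilde x\in\pi^{-1}(x)$. Send all other $v$ to the base point. This is the usual transfer. It is a stable section of degree $[\Sigma_n:H]$, which is prime to $p$.

Thus $E^{*k}$ is stably solvable. By (3),
$$\dim K=(d-1)(n-1)<2(d-1)(n-D)=2k-2.$$
Proposition 2.2(a) gives a section, so $g(d,n)\le k$. ∎

### Proof of Theorem C

**Upper bound.** We combine Theorem B with an inequality of Dranishnikov [Dr, Theorem 4.5]. Here is a direct proof of the case we need.

By Theorem B, there are open sets $U_0,\dots,U_e$ covering $K$ which lift to $F(d,n)$. Subdivide $K$ and colour its vertices so that the open star of a vertex of colour $i$ lies in $U_i$.

For a simplex $\sigma$, let $a(\sigma)+1$ be its number of colours, and put $b(\sigma)=\dim\sigma-a(\sigma)$. Both $a$ and $b$ are nondecreasing under inclusion of simplices. Define the *level* of $\sigma$ to be
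$$a(\sigma)+\left\lfloor\frac{b(\sigma)}{d-1}\right\rfloor.$$
Since $a(\sigma)\le e$, every level is at most
$$e+\frac{\dim K-e}{d-1}=e+D-1.$$

Let $K_l$ be the full subcomplex of $K'$ on the barycentres of level $l$. On a component of $K_l$, both summands of the level are constant. Hence the set of colours is constant, and $\dim\sigma$ takes at most $d-1$ values.

The component therefore lies in some $U_i$ and has dimension at most $d-2$. It lifts to the $(d-2)$-connected space $F(d,n)$, so it is null-homotopic in $K$.

The open star of $K_l$ in $K'$ deformation retracts onto $K_l$. These open stars cover $K$, so $\operatorname{cat}K\le e+D-1$.

**Lower bound.** Choose $p$ with $D_p(n)=D$, and write $n=n_1+\dots+n_D$ as a sum of powers of $p$. Put
$$H=\prod_i\Sigma_{n_i},\qquad\widetilde X=F(d,D)\times\prod_iF(d,n_i),\qquad X=\widetilde X/H.$$
We first show $\operatorname{cat}X\le\operatorname{cat}B(d,n)$, by an argument in the spirit of the Félix–Halperin mapping theorem.

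Define an $H$-map $\iota:\widetilde X\to F(d,n)$ by placing the $i$th configuration in a small ball about the $i$th point:
$$\iota(x;y^1,\dots,y^D)=\left(x_i+s(x)\frac{y^i_a}{1+|y^i_a|}\right)_{i,a}.$$
Here $s$ is positive and continuous, and $s(x)<|x_i-x_j|/3$ for $i\ne j$. The map $\iota$ has a nonequivariant homotopy left inverse $\kappa$. It sends a configuration to the first points of its $D$ blocks, together with the blocks themselves.

Let $U\subset B(d,n)$ be open with null-homotopic inclusion. Let $V$ be a component of its preimage in $X$. By homotopy lifting, $V\to F(d,n)/H$ is null-homotopic, so it has a null-homotopic lift to $F(d,n)$.

The covering $\widetilde X\to X$ is the pullback of $F(d,n)\to F(d,n)/H$. We therefore obtain a lift $\ell:V\to\widetilde X$ with $\iota\ell$ null-homotopic. Then $\ell\simeq\kappa\iota\ell$ is null-homotopic, and so is $V\hookrightarrow X$. Since $X$ is connected, this proves $\operatorname{cat}X\le\operatorname{cat}B(d,n)$.

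Now $X=F(d,D)\times\prod_iB(d,n_i)$. Let $u$ be the product of the Euler classes in (F3). It has degree $e$ and is pulled back from $BH$. By (F2), (F3) and the Künneth theorem, there are positive-degree classes $v_1,\dots,v_{D-1}$ from the first factor with
$$u\,v_1\cdots v_{D-1}\ne0.$$

Suppose $X$ were covered by $e+D-1$ open sets with null-homotopic inclusions. On the union of the first $e$ sets, the classifying map to $BH$ factors up to homotopy through the $(e-1)$-dimensional complex $H^{*e}/H$. So $u$ vanishes there. The class $v_i$ vanishes on the $i$th remaining set. The relative cup product would then force $u\,v_1\cdots v_{D-1}=0$, a contradiction.

Hence $\operatorname{cat}B(d,n)\ge\operatorname{cat}X\ge e+D-1$. ∎
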